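\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\gL}{\Lambda}
\newcommand{\gD}{\Delta}
\newcommand{\gb}{\beta}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tf}{\textsc{f}}
\newcommand{\sD}{\mathsf D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}

\title{The Harris criterion for planar Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $q$-state Potts model on $\bbZ^2$, and more generally the random-cluster model with $q>1$, with IID bounded ferromagnetic couplings. Their law is only assumed to be non-degenerate, so bond dilution is included and the disorder may be weak or strong. We prove that the quenched free energy cannot have a specific heat exponent $\alpha\in(0,1)$. The singularities of the pure three and four state models, for which $\alpha=1/3$ and $\alpha=2/3$, are therefore destroyed by any amount of disorder, as predicted by Harris. The theorem uses no hyperscaling assumption and no self-duality, but it does not assert that an exponent exists. We also show that, under a weak non-degeneracy condition on crossing probabilities, the energy density is Lipschitz up to the square of a logarithm. The main tool is a bound on the surface tension in terms of circuits that alternate between two independent replicas.
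\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Real materials contain impurities, and one would like to know which features of a phase transition survive them. In 1974 A.~B.~Harris \cite{H} proposed an answer for ferromagnets with random couplings. If the specific heat of the pure system diverges like $|\gb-\gb_c|^{-\alpha}$ with $\alpha>0$, then disorder is {\sl relevant}: however weak, it changes the critical behavior. The disordered system is in turn expected to satisfy $\alpha\le0$.

For interface pinning models much of this picture is a theorem. Giacomin and Toninelli \cite{GT} proved that the quenched free energy of one dimensional pinning models is at most quadratic at criticality. Giacomin and Lacoin \cite{GL,GL2} showed that it is exactly quadratic for the lattice free field in dimension $d\ge3$, and Lacoin \cite{L} that the transition has infinite order for $d=2$. The introduction of \cite{GL} stresses that the corresponding question for diluted spin systems, which is the one Harris asked, was open. Pinning models have a phase in which the free energy vanishes identically, and spin systems offer no such reference point.

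The standard test for the criterion is the planar Potts model, for which $\alpha\in(0,1)$ when $2<q\le4$. Two general results apply to its disordered version. Aizenman and Wehr \cite{AW} proved that there is no latent heat in two dimensions; see \cite{CS} for consequences at self-dual points and \cite{DHP,round} for quantitative versions. This gives no constraint on a continuous transition. Chayes, Chayes, Fisher and Spencer \cite{CCFS1,CCFS2} proved that a finite size correlation length exponent satisfies $\nu\ge2/d$. This gives $\alpha\le0$ if one assumes the hyperscaling relation $2-\alpha=d\nu$, which is unproved here and is believed to fail in some disordered systems. More precise information is available when the disorder vanishes with the size of the system \cite{AM}, or in the marginal case $q=2$ with weak disorder \cite{OA}.

In this paper we work with an arbitrary $q>1$ and a fixed disorder law. The results are the following.
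\begin{enumerate}
\item The disordered model has no specific heat exponent in $(0,1)$. To our knowledge, this is the first proof that disorder changes the exponent of the free energy at a continuous transition of a short range spin model.
\item If the influence of the boundary condition on the energy at distance $n$ decays with a positive exponent, then this exponent is at least $1$.
\item If the model does not look first order at any large scale, in a sense expressed by one crossing probability, then the energy density has modulus of continuity at most $u(\log u)^2$.
\end{enumerate}

\section{Model and results}

\subsection{The disordered model}
We identify an edge of $\bbZ^2$ with its midpoint and write $\|\cdot\|$ for the sup norm. For $x\in\bbZ^2$ set
\[
\gL_n(x):=\{e:\|e-x\|\le n\},\qquad A_n(x):=\{e:n<\|e-x\|<2n\},
\]
and omit $x$ when it is the origin. Let $(J_e)$ be IID variables with values in $[0,1]$ that are not almost surely constant. Their law is $\bbP$. Fix a real number $q>1$, and for $\gb>0$ set $p_e:=1-e^{-\gb J_e}$.

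For a finite edge set $H$ and $b\in\{0,1\}$, the random-cluster measure on $\{0,1\}^H$ is
\begin{equation}
\phi^b_H(\go):=\frac{q^{k^b(\go)}}{Z^b_H(p)}\prod_{e\in H}p_e^{\go_e}(1-p_e)^{1-\go_e}.
\end{equation}
Here $k^b$ counts the open clusters meeting the vertices of $H$ when all edges outside $H$ are in state $b$. For integer $q$, the quantity $e^{\gb\sum_H J_e}Z^0_H$ is the partition function of the Potts model with weight $\exp(\gb\sum J_{xy}\ind_{\sigma_x=\sigma_y})$. The quenched free energy per edge is
\begin{equation}
\tf(\gb):=\lim_{n\to\infty}\frac{f^b_n(\gb)}{|\gL_n|},\qquad
f_n^b(\gb):=\bbE\log\Big(e^{\gb\sum_{\gL_n}J_e}Z^b_{\gL_n}\Big).
\end{equation}
It is convex and does not depend on $b$. We fix an arbitrary $\gb>0$, the interesting choice being the critical point. The singularity at $\gb$ is measured by the increment of the energy density and by its exponents:
\begin{equation}
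\begin{gathered}
\sD(u):=\tf'_+(\gb+u)-\tf'_-(\gb-u),\\
\underline\gamma:=\liminf_{u\searrow0}\frac{\log\sD(u)}{\log u},\qquad
\overline\gamma:=\limsup_{u\searrow0}\frac{\log\sD(u)}{\log u}.
\end{gathered}
\end{equation}
A specific heat exponent $\alpha\in(0,1)$ means $\underline\gamma=\overline\gamma=1-\alpha$. If the two sides of $\gb$ have different exponents, $\alpha$ is the larger one.

\subsection{The pure model}
For constant $J$ the transition is continuous if $q\le4$ \cite{DST} and discontinuous if $q>4$ \cite{DGHMT}. The formula of den Nijs \cite{dN} gives $\alpha\in(0,2/3]$ for $2<q\le4$, with $\alpha=1/3$ at $q=3$ and $\alpha=2/3$ at $q=4$. For the rigorous theory of the pure thermal exponents we refer to \cite{DM} and to the recent preprint \cite{therm}. These results are needed only to interpret ours.

\subsection{The main results}

\begin{theorem}\label{th:main}
For every $q>1$, every $\gb>0$ and every non-degenerate law of $J$ on $[0,1]$, there is no $\alpha\in(0,1)$ such that
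\begin{equation}
\sD(u)=u^{1-\alpha+o(1)}\qquad\text{as }u\searrow0.
\end{equation}
More precisely, if $0<\overline\gamma<1$ then $\overline\gamma\ge1/(2-\underline\gamma)>\underline\gamma$.
\end{theorem}

This is deduced from a statement on boundary conditions. Let $e_0$ be an edge at the origin and consider the non-increasing sequence
\begin{equation}
\gD_n:=\bbE\big[\phi^1_{\gL_n}(\go_{e_0})-\phi^0_{\gL_n}(\go_{e_0})\big].
\end{equation}

\begin{theorem}\label{th:mix}
Under the same assumptions,
\begin{equation}
\limsup_{n\to\infty}\frac{\log(1/\gD_n)}{\log n}\in\{0\}\cup[1,\infty].
\end{equation}
\end{theorem}

Throughout, a circuit in an annulus is required to surround the hole. For an integer $M\ge2$ set
\begin{multline}
\varpi_M(n):=\bbE\phi^1_{\gL_{Mn}}(\text{no open circuit in }A_n)\\
+\bbE\phi^0_{\gL_{Mn}}(\text{no dual-open circuit in }A_n).
\end{multline}
A small value of $\varpi_M(n)$ means that at scale $n$ each boundary condition imposes its own phase, as at a first order transition.

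\begin{theorem}\label{th:rsw}
If moreover $\liminf_n\varpi_M(n)>0$ for some $M$, then there is $C$ such that for $n$ large and $u$ small
\begin{equation}
\gD_n\le C\,\frac{\log n}{n}\qquad\text{and}\qquad \sD(u)\le Cu(\log u)^2.
\end{equation}
\end{theorem}

\subsection{Discussion, outline of the proof and organization}

\subsubsection{What remains open}
We expect the hypothesis of Theorem~\ref{th:rsw} to hold always, but we do not prove it. Theorem~\ref{th:main} thus leaves two alternatives to $\alpha\le0$. The exponent could fail to exist, or $\sD(u)$ could vanish more slowly than every power of $u$ (it does vanish, see Remark~\ref{rem:AW}). Neither is compatible with the pure behavior. Numerical work \cite{CJ} finds $\nu$ close to $1$ for the disordered model, which suggests that the threshold $\alpha=0$ is nearly attained.

\subsubsection{The argument}
Let $T_n$ be the free energy of interaction between the two boundaries of an annulus of size $n$. We call it the {\sl surface tension}. A tilt of the disorder gives $\gD_{8n}\le C\,\bbE T_n/n$. The problem is therefore to exclude a polynomial growth of $T_n$, that is, a violation of hyperscaling.
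\begin{enumerate}
\item Call a scale {\sl screening} if, with positive $\bbP$-probability, the disorder in an annulus of that size produces a circuit in spite of adverse boundary conditions. A decay of $\gD_n$ with exponent in $(0,1)$ yields infinitely many screening scales.
\item The surface tension is at most a sum of local contributions along any ring of mesoscopic boxes, up to a logarithmic error per box. The error accounts for the non-local interaction of the random-cluster model. It is negligible when $T_n$ is polynomially large.
\item In that regime, one screening scale $r$ forces all scales from a multiple of $r$ up to $r^{1+c}$ to be screening.
\item Each group of screening scales accounts for a fixed share of the variance of a certain free energy difference, unless $T_n$ drops by a large factor. Hence $T_n$ falls to logarithmic size before scale $r^{1+c}$, a contradiction.
\end{enumerate}

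\subsubsection{Sources of the ideas}
The tilt is the mechanism of \cite{AW,CCFS1}, and of the upper bounds in \cite{GT,GL}. Bounding a surface tension by the disagreement along a cut is due to Aizenman and Peled \cite{AP}, for the random field Ising model. The plan of first blocking the disagreement with positive probability, and then gaining from many scales, comes from the work of Ding and Xia \cite{DX} and of Aizenman, Harel and Peled \cite{AHP} on that model. Their arguments use a local interaction and a disorder coupled to the disagreement itself, and here we have neither. The role of $\gD_n$, and its comparison across scales through circuits, is taken from \cite{DM}. The use of orthogonal variables attached to mesoscopic boxes is close to Garban's four-arm bound in \cite{SS}. We believe the two-replica bound of Section~\ref{sec:cut} and the variance argument of Section~\ref{sec:var} to be new.

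\subsubsection{Organization}
Section~\ref{sec:tilt} reduces Theorem~\ref{th:main} to Theorem~\ref{th:mix}. Sections~\ref{sec:screen} to \ref{sec:var} contain the four steps above, and the proofs are completed in Section~\ref{sec:end}. Constants $c,C>0$ may change from line to line and never depend on a length scale. A {\sl dyadic} number is a power of $2$.

\subsection{Basic facts on the random-cluster model}\label{sec:facts}
Cover the plane by closed square {\sl tiles} of side $1/2$ centered on $\frac12\bbZ^2$. Each tile is centered at a vertex, an edge or a face. Vertices and open edges are black (color $1$), while faces and closed edges are white (color $0$). At each tile corner the vertex and the face are diagonally opposite. The boundary between the colors is therefore a disjoint union of simple curves, the {\sl interfaces}. Open and dual-open circuits are black and white circuits. We also write $A_n(x)$ for the union of the tiles whose center $z$ satisfies $n<\|z-x\|<2n$, and similarly for boxes.

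We use freely the FKG inequality, the domain Markov property, and monotonicity in $p$ and in the boundary condition \cite{Gr}. In particular, if $H\subset H'$ then $\phi^0_H\preceq\phi^0_{H'}\preceq\phi^1_{H'}\preceq\phi^1_H$ on $H$. Conditioning on the outermost circuit gives the following, in any domain containing $\gL_{2n}$:
\begin{equation}\label{eq:outer}
\begin{gathered}
\text{given a black circuit in $A_n$, the law on $\gL_n$ is $\succeq\phi^1_{\gL_{2n}}$;}\\
\text{given a white circuit in $A_n$, the law on $\gL_n$ is $\preceq\phi^0_{\gL_{2n}}$.}
\end{gathered}
\end{equation}
Duality exchanges the colors and the two boundary conditions, and it preserves the class of IID environments $p$ with values in $[0,1]$. When we treat one color only, the proof for the other is the same on the dual lattice. Inequalities for a fixed environment are proved for $0<p_e<1$ and extend by continuity.

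For a box $\gL$ set
\begin{equation}
G_\gL(p):=\log\frac{Z^1_\gL(p)}{Z^0_\gL(p)}=\log\phi^0_\gL\big[q^{k^1-k^0}\big].
\end{equation}
Since $k^1-k^0$ is increasing in $\go$, the function $G_\gL$ is increasing in $p$. Its oscillation is at most $C$ times the side of $\gL$. For $Q\subset\gL$ and $\eta\in\{0,1\}^Q$, let $p^{Q\to\eta}$ be $p$ with its values on $Q$ replaced by $\eta$. Put
\[
t^0(Q,\gL):=G_\gL(p)-G_\gL(p^{Q\to0}),\qquad t^1(Q,\gL):=G_\gL(p^{Q\to1})-G_\gL(p).
\]
Both are non-negative. On $Q$, the density of $\phi^1_\gL$ with respect to $\phi^0_\gL$ is $\exp(G_\gL(p^{Q\to\eta})-G_\gL(p))$. Hence, for every event $\mathcal A$ depending only on $Q$,
\begin{equation}\label{eq:t}
t^b(Q,\gL)=\log\frac{\phi^b_\gL(\go\equiv b\text{ on }Q)}{\phi^{1-b}_\gL(\go\equiv b\text{ on }Q)},\qquad
\phi^{1-b}_\gL(\mathcal A)\ge e^{-t^b(Q,\gL)}\phi^b_\gL(\mathcal A).
\end{equation}
The first formula shows that $t^b(Q,\gL)$ decreases as $\gL$ grows. The surface tension is
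\begin{equation}
T_n:=G_{\gL_{4n}}(p^{\gL_n\to1})-G_{\gL_{4n}}(p^{\gL_n\to0})\in[0,Cn].
\end{equation}
It is the oscillation of $G_{\gL_{4n}}$ in the variables of $\gL_n$, and it does not depend on these variables.

\section{Tilting the disorder: from the free energy to the boundary influence}\label{sec:tilt}

Let $\bbP_s$ be the IID law whose marginal has density proportional to $e^{sJ}$ with respect to that of $\bbP$. Set
\[
\tilde\sD(s):=\lim_{n\to\infty}\Big(\bbE_s\phi^1_{\gL_n}(\go_{e_0})-\bbE_{-s}\phi^0_{\gL_n}(\go_{e_0})\Big),\qquad s_n:=\frac1{n\log n}.
\]

\begin{proposition}\label{prop:tilt}
For $n$ large and $u>0$ small,
\begin{gather}
\tilde\sD(u)\le C(\sD(Cu)+u),\qquad \sD(u)\le C(\tilde\sD(Cu)+u),\label{eq:equiv}\\
n\gD_{8n}\le C\,\bbE T_n,\label{eq:ccfs}\\
\gD_{2n}\le C\big(\sD(u)+(nu)^{-1}\big),\label{eq:aw}\\
\tilde\sD(u)\le C\Big(\frac u{s_n}\tilde\sD(s_n)+u+\gD_n+n^{-2}\Big)\quad\text{if }u\le s_n.\label{eq:bern}
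\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}, given Theorem~\ref{th:mix}]
Suppose that $0<\overline\gamma<1$ and $\overline\gamma(2-\underline\gamma)<1$. Choose $\gamma_1<\underline\gamma$ and $\gamma_2\in(\overline\gamma,1)$ with $\gamma_2(2-\gamma_1)<1$. By \eqref{eq:equiv}, $u^{\gamma_2}\le\tilde\sD(u)\le u^{\gamma_1}$ for small $u$. We can pick $\mu$ with
\[
1<\frac{1-\gamma_1}{1-\gamma_2}<\mu<\frac1{\gamma_2}.
\]
For $u=n^{-\mu}$, every term on the right of \eqref{eq:bern} other than $\gD_n$ is $o(u^{\gamma_2})$. Thus $\gD_n\ge cn^{-\mu\gamma_2}$ for all large $n$, with $\mu\gamma_2<1$. On the other hand $\overline\gamma>0$, so \eqref{eq:aw} with $n=\lceil u^{-2}\rceil$ gives $\gD_n\le n^{-c}$ infinitely often. This contradicts Theorem~\ref{th:mix}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tilt}]
Let $\Phi$ be the probability of an increasing event in finite volume. As a function of $v=e^{\gb J_e}-1$ it has the form $(a+a'v)/(1+zv)$ with $z\in[1/q,1]$. So $\partial_{J_e}\Phi$ lies in $[0,C]$, and it changes by a bounded factor as $J_e$ ranges over $[0,1]$. We have
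\[
\partial_s\bbE_s\Phi=\sum_e\mathrm{Cov}_s(\Phi,J_e),\qquad \gb\,\partial_\gb\Phi=\sum_eJ_e\partial_{J_e}\Phi.
\]
Compute each covariance with the other couplings fixed. Since $J$ has positive variance, we get
\begin{equation}\label{eq:comp}
\partial_s\bbE_s\Phi\asymp\bbE_s\sum_e\partial_{J_e}\Phi\asymp\partial_\gb\bbE_s\Phi,
\end{equation}
uniformly in the volume, in $|s|\le1$, and locally in $\gb$. In the same way $G_\gL=\log\frac{1+z_1v}{1+z_0v}+\mathrm{const}$ with $1/q\le z_0\le z_1\le1$, and $v\partial_vG_\gL=\phi^1_\gL(\go_e)-\phi^0_\gL(\go_e)$. Hence
\begin{equation}\label{eq:covG}
\bbE_s\big[\phi^1_\gL(\go_e)-\phi^0_\gL(\go_e)\big]\le C\,\mathrm{Cov}_s(G_\gL,J_e).
\end{equation}
Take $s=0$ and $\gL=\gL_{4n}$, and sum over $e\in\gL_n$. The left side is at least $|\gL_n|\gD_{8n}$. The right side is at most $C\,\bbE T_n\,\bbE|\sum_{\gL_n}(J_e-\bbE J_e)|\le Cn\,\bbE T_n$. This proves \eqref{eq:ccfs}.

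Next, with $\mathsf w_\gb(J):=J/(1-e^{-\gb J})$ and $\mathsf w_\gb(0):=1/\gb$,
\[
\partial_\gb f^b_n=\bbE\sum_{e\in\gL_n}\mathsf w_\gb(J_e)\phi^b_{\gL_n}(\go_e)
=\bbE\sum_{e=xy\in\gL_n}J_e\Big(\frac1q+\frac{q-1}q\,\phi^b_{\gL_n}(x\leftrightarrow y)\Big).
\]
So $f_n^b$ is convex. By monotonicity in the domain, $\partial_\gb f_n^b/|\gL_n|$ converges to
\[
U^b:=\lim_n\bbE\big[\mathsf w_\gb(J_{e_0})\phi^b_{\gL_n}(\go_{e_0})\big].
\]
It is at most $U^0$ if $b=0$ and at least $U^1$ if $b=1$. Convexity gives $\tf'_-\le U^0\le U^1\le\tf'_+$. The weight $\mathsf w_\gb$ is bounded above, bounded below, and locally Lipschitz in $\gb$. Therefore \eqref{eq:equiv} holds with $\tilde\sD(u)$ replaced by the increment of the edge density between $\gb-u$ (free) and $\gb+u$ (wired). By \eqref{eq:comp}, a small tilt $s$ moves this density by an amount lying between the effects of shifting $\gb$ by $cs$ and by $Cs$. This proves \eqref{eq:equiv}.

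Since $|f^1_n-f^0_n|\le Cn$, convexity also gives
\[
\partial_\gb f^1_n(\gb)\le\partial_\gb f_n^0(\gb+u)+Cn/u\le|\gL_n|\,\tf'_+(\gb+u)+Cn/u.
\]
Symmetrically, $\partial_\gb f^0_n(\gb)\ge|\gL_n|\,\tf'_-(\gb-u)-Cn/u$. The difference of these two derivatives is at least $c|\gL_n|\gD_{2n}$, whence \eqref{eq:aw}.

Finally, let $|s|,|s'|\le s_n$. By Hoeffding's inequality, the density of $\bbP_s$ with respect to $\bbP_{s'}$ on $\gL_n$ exceeds $2$ with $\bbP_s$-probability at most $e^{-c(\log n)^2}$. So for any function $Y$ of the couplings of $\gL_n$ with $0\le Y\le Cn^2$,
\begin{equation}\label{eq:contig}
\bbE_sY\le2\bbE_{s'}Y+n^{-2}.
\end{equation}
Let $h(s):=\bbE_s\phi^1_{\gL_n}(\go_{e_0})$. Applying \eqref{eq:contig} to $\phi^1_{\gL_n}(\go_{e_0})-\phi^0_{\gL_n}(\go_{e_0})$ yields
\begin{equation}\label{eq:sand}
\big|\tilde\sD(u)-(h(u)-h(-u))\big|\le2\gD_n+n^{-2}\qquad\text{for }u\le s_n.
\end{equation}
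By \eqref{eq:comp} and \eqref{eq:contig}, on $[-s_n,s_n]$ we have
\[
\max h'\le C\min h'+C\le C\,\frac{h(s_n)-h(-s_n)}{s_n}+C.
\]
Together with \eqref{eq:sand}, used at $u$ and at $s_n$, this gives \eqref{eq:bern}.
\end{proof}

\begin{rem}\label{rem:AW}
The argument of \cite{AW} shows that $\sD(0+)=0$ for all the laws considered here. Indeed, otherwise $\gD_\infty:=\lim\gD_n>0$ by \eqref{eq:equiv} and \eqref{eq:sand}. By the ergodic theorem, the average of $\phi^1_{\gL_n}(\go_e)-\phi^0_{\gL_n}(\go_e)$ over $e\in\gL_n$ then exceeds $\gD_\infty/2$ with probability tending to $1$. For fixed $a$, this persists under $\bbP_s$ for $s\le a/n$, because the density on $\gL_n$ is bounded in $L^2$. By \eqref{eq:covG}, $\bbE_{a/n}G_{\gL_n}-\bbE G_{\gL_n}\ge ca\gD_\infty n$, which is impossible for large $a$.
\end{rem}

\section{Screening scales}\label{sec:screen}

We say that a dyadic scale $\rho$ is {\sl $\gep$-screening with color $b$} if
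\begin{equation}
\bbE\phi^{1-b}_A(\text{there is a circuit of color $b$ in }A)\ge2\gep\qquad\text{for }A\in\{A_\rho,A_{2\rho}\}.
\end{equation}
At such a scale we attach three objects to $x\in\bbZ^2$. The {\sl core} is $\gL_{2\rho}(x)$. The {\sl block} is the set of edges in $x+[-4\rho,4\rho)^2$. The event $\cB_x$ is that $\phi^{1-b}_{A_{2\rho}(x)}$ gives probability at least $\gep$ to a circuit of color $b$. It depends only on the block, and $\bbP(\cB_x)\ge\gep$.

Suppose that $b=0$, and let $\gL\supset\gL_{4\rho}(x)$. By \eqref{eq:outer} and \eqref{eq:t}, we have $t^0(\gL_{2\rho}(x),\gL)\le\log(1/\gep)$ on $\cB_x$. The event $\cB_x$ is decreasing in $p$, whereas $G_\gL(p^{\gL_{2\rho}(x)\to0})$ is increasing. The FKG inequality for $\bbP$ therefore gives
\begin{equation}\label{eq:block}
\bbE[G_\gL]-\bbE[G_\gL\mid\cB_x]\ \ge\ \bbE\big[t^0(\gL_{2\rho}(x),\gL)\big]-\log(1/\gep).
\end{equation}
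This also holds conditionally on the environment outside the block. In words, the disorder in a block can imitate the closing of the whole core.

\begin{lemma}\label{lem:rsw}
Given $M$ and $\delta>0$, there are a dyadic $K$ and $\gep>0$ with the following property. If $n\ge4$ is dyadic and $\varpi_M(n)\ge\delta$, then $Kn$ is $\gep$-screening with one of the two colors.
\end{lemma}

\begin{proof}
Let $\mathcal C(m,m')$ be the event that $[-m,m]\times[-m',m']$ has an open left-right crossing. By \cite[Theorem~1]{KST}, there is an increasing homeomorphism $\psi$ of $[0,1]$ such that
\[
\nu(\mathcal C(8m,m))\ge\psi\big(\nu(\mathcal C(m,8m))\big)
\]
for all $m\ge1$ and all positively associated bond percolation measures $\nu$ that are invariant under the symmetries of $\bbZ^2$.

Suppose that the second term of $\varpi_M(n)$ is at least $\delta/2$; the other case is dual. Select each line $\{x_1=i+\frac12\}$ and $\{x_2=i+\frac12\}$, $i\in\bbZ$, independently with probability $1/n$. Delete the edges crossing the selected lines, which splits the lattice into finite rectangles. Let $\nu$ be the random-cluster measure on the resulting graph, averaged over the lines and over $p$. It is invariant. It is positively associated, by the FKG inequality for the quenched measure and then for the independent variables.

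With probability at least $c(M)$ no selected line meets $\gL_{Mn}$. Thus $A_n$ has an open crossing with $\nu$-probability at least $c\delta$, and $\nu(\mathcal C(n/4,2n))\ge c\delta/4$. Consequently $\nu(\mathcal C(2n,n/4))\ge2c_1$ for some $c_1=c_1(M,\delta)>0$. Choose $L$ so that, with probability at least $1-c_1$, selected lines separate $\gL_{2n}$ from the complement of $\gL_{Ln}$. Comparing boundary conditions, we obtain
\[
\bbE\phi^0_{\gL_{Ln}}\big(\mathcal C(2n,n/4)\big)\ge c_1.
\]
Take a dyadic $K\ge20L$ and $A\in\{A_{Kn},A_{2Kn}\}$. A circuit in $A$ is produced by at most $CK$ translates and rotations of this crossing, each with its box $\gL_{Ln}$ inside $A$. The two FKG inequalities give the claim with $2\gep=c_1^{CK}$.
\end{proof}

\begin{lemma}\label{lem:start}
Suppose that for some $\theta\in(0,1/2)$ and $c>0$ we have $\gD_n\ge n^{-1+2\theta}$ for all large $n$, and $\gD_n\le n^{-c}$ infinitely often. Then for some $\gep_0>0$ there are infinitely many $\gep_0$-screening scales.
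\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rsw}, it suffices to show that $\varpi_{16}(n)$ does not tend to $0$ along dyadic $n$. Let $X$ be the sum of the two quenched probabilities that define $\varpi_{16}(n)$, and set
\[
I_m(x):=\phi^1_{\gL_m(x)}(\go_{x+e_0})-\phi^0_{\gL_m(x)}(\go_{x+e_0}).
\]
For $\|x\|\le n/2$ we have $\gL_{n/2}(x)\subset\gL_n$, $\gL_{2n}\subset\gL_{4n}(x)$ and $\gL_{8n}(x)\subset\gL_{16n}$. Under $\phi^b_{\gL_{16n}}$, use \eqref{eq:outer} when $A_n$ has a circuit of color $b$, and otherwise use the worst boundary condition on $\gL_{n/2}(x)$. This gives $I_{8n}(x)\ge I_{4n}(x)-XI_{n/2}(x)$. With $\bar I$ the average of $I_{n/2}(x)$ over $\|x\|\le n/2$, we deduce
\begin{equation}\label{eq:boost}
\gD_{8n}\ge\gD_{4n}-\big(2\varpi_{16}(n)\,\bbE\bar I^2\big)^{1/2}.
\end{equation}

Call a dyadic $N$ a {\sl record} if it maximizes $m^{1-\theta}\gD_m$ among dyadic $m\le N$. There are infinitely many records. Suppose that $4n$ is one, and let $d=\|x-y\|$. Since $I_m$ decreases in $m$ and disjoint boxes are independent,
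\[
\bbE\big[I_{n/2}(x)I_{n/2}(y)\big]\le C\gD^2_{1\vee\lfloor d/3\rfloor}\le C\Big(\frac n{d+1}\Big)^{2-2\theta}\gD_{4n}^2.
\]
Summing, $\bbE\bar I^2\le C\gD_{4n}^2$. If $\varpi_{16}(n)\to0$, then \eqref{eq:boost} gives $\gD_{2N}\ge(1-o(1))\gD_N$ at large records $N$, so that $2N$ is again a record. By induction $\gD_N=N^{-o(1)}$, contrary to the assumption.
\end{proof}

\section{Two replicas: an upper bound on the surface tension}\label{sec:cut}

Let $A$ be a square annulus made of tiles, and let $(\go,\go')$ be a pair of configurations. A {\sl $k$-circuit} in $A$ is a closed curve with non-zero winding number around the hole, made of at most $k$ pieces. Each piece must lie either in the union of the $\go$-black tiles of $A$, or in the union of the $\go'$-white tiles of $A$. Let $\cM_k(A)$ be the event that a $k$-circuit exists. It is increasing in $\go$ and decreasing in $\go'$. For an edge set $H\supset A$ define the {\sl cost}
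\begin{equation}
\kappa(A,H):=\min_{k\ge1}\Big\{k\zeta-\log\big(\phi^0_H\otimes\phi^1_H\big)(\cM_k(A))\Big\}.
\end{equation}
Here $\zeta:=C_0\log N$, where $N$ is an upper bound on the scales under consideration and $C_0=C_0(q)$ is large. The cost decreases as $H$ grows. We show that it dominates the surface tension, that it is subadditive, and that at screening scales it is controlled by $t^b$.

Let $R_n$ be the union of the tiles whose center has norm in $[3n/2,3n]$, and let $H_n:=\gL_{4n}\setminus\gL_n$.

\begin{proposition}\label{prop:cut}
For even $n$ with $4\le n\le N$, we have $T_n\le\kappa(R_n,H_n)$.
\end{proposition}

\begin{lemma}\label{lem:sub}
Let $(x_i)$ be a closed nearest neighbor path in $2\rho\bbZ^2$ that winds around the hole of $A$. Suppose that $\gL_{2\rho}(x_i)\subset A$ and $A_\rho(x_i)\subset H^{(i)}\subset H$ for all $i$. Then
\[
\kappa(A,H)\le\sum_i\kappa\big(A_\rho(x_i),H^{(i)}\big).
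\]
\end{lemma}

\begin{lemma}\label{lem:local}
Let $2\le\rho\le N$ be $\gep$-screening with color $b$. There is a function $Y\ge0$ of the environment in $A_\rho$, with $\bbE Y\le C(\gep,q)$, such that for every box $\gL\supset\gL_{2\rho}$
\[
\kappa(A_\rho,\gL)\le t^b(\gL_{2\rho},\gL)+\zeta Y.
\]
\end{lemma}

\subsection{Proof of Proposition~\ref{prop:cut}}
There is in general no outermost $k$-circuit on which to condition. We replace it by a curve made of interface arcs. This curve is not unique, but there are few of them.

\subsubsection{Step 1: frames}
Let $\tilde\go$ be $\go$ with all edges outside $R_n$ closed, and let $\tilde\go'$ be $\go'$ with all edges outside $R_n$ open. A {\sl frame} is a counterclockwise Jordan curve $\Gamma$ made of tile sides, which surrounds the origin and stays within distance $1$ of $R_n$. It comes with a division into at most $k$ arcs, each labeled black or white. The frame is {\sl realized} if
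\begin{itemize}
\item each black arc follows an interface of $\tilde\go$, with black on its left;
\item each white arc follows an interface of $\tilde\go'$, with white on its left.
\end{itemize}
For given $(\go,\go')$, a realized frame is determined by its junction points and labels. Hence at most $(Cn^2)^k$ frames are realized.

We claim that some frame is realized on $\cM_k(R_n)$. Orient a $k$-circuit so that its winding number is positive. Each piece lies in a black component of $\tilde\go$ or in a white component of $\tilde\go'$. Let $V_i$ be the closed topological disc bounded by the outer interface of the $i$-th component. If some $V_i$ contains the origin, its boundary is a realized frame. So assume that none does.

If two consecutive discs are nested, discard the smaller and merge the two pieces. Repeat until no such pair remains. At least two discs are left, because the winding number is not zero. Let $z_i$ be the junction between pieces $i$ and $i+1$. Its connected component in $V_i\cap V_{i+1}$ contains a tile corner $z_i'\in\partial V_i\cap\partial V_{i+1}$. To see this, note that the component meets one of the two boundaries, say $\partial V_i$. Following $\partial V_i$ from there, we either reach such a point or find that $\partial V_i\subset V_{i+1}$, which is excluded.

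Move each $z_i$ to $z_i'$ within this component. Then replace piece $i$ by the counterclockwise arc of $\partial V_i$ from $z'_{i-1}$ to $z'_i$. The winding number is unchanged, since $V_i$ is simply connected and avoids the origin. We now have a closed curve with positive winding number, made of at most $k$ correctly oriented interface arcs.

Take a shortest curve of this kind. If it visited a point twice, it would split there into two shorter closed curves. Each would have at most $k$ arcs, and one would have positive winding number. So the curve is simple, and it is a realized frame.

\subsubsection{Step 2: comparison inside a frame}
Let $P:=\phi^0_{\gL_{4n}}\otimes\phi^1_{\gL_{4n}}$ and $\cI^b:=\{\go\equiv b\text{ on }\gL_n\}$. Fix a frame $\Gamma$, and let $E_\Gamma\supset\gL_n$ be the set of edges whose tile is inside it. Condition on $\Gamma$ being realized and on both configurations outside $E_\Gamma$. Within $E_\Gamma$, this requires only two things. The set $O$ of edges adjacent to black arcs is open in $\go$, and the set $O'$ of edges adjacent to white arcs is closed in $\go'$. The conditional law is thus a product $\mu\otimes\mu'$ of random-cluster measures.

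Let $S$ be the set of vertices whose tile has a side on a black arc. Consider a vertex $v$ incident both to an edge of $E_\Gamma\setminus O'$ and to an edge outside $E_\Gamma$. If $v$ were outside $\Gamma$, it would lie on the right of a white arc and the first edge would be in $O'$. So $v$ is inside, and it lies on the left of a black arc. That is, $v\in S$. The boundary condition of $\mu'$ therefore involves only vertices of $S$.

Let $\hat\mu$ be $\mu$ with all of $S$ wired together. Then $\mu'\preceq\hat\mu$. The vertices along one black arc are already connected by edges of $O$, so the wiring lowers the number of clusters by at most $k$. It follows that
\begin{equation}\label{eq:swap}
\mu(\cI^1)\,\mu'(\cI^0)\ge q^{-k}\mu(\cI^0)\,\mu'(\cI^1).
\end{equation}

\subsubsection{Step 3: conclusion}
Integrate \eqref{eq:swap} and sum over all frames. By Step~1,
\begin{align*}
(Cn^2)^kP(\cI^1\times\cI^0)&\ge q^{-k}P\big((\cI^0\times\cI^1)\cap\cM_k(R_n)\big)\\
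&=q^{-k}P(\cI^0\times\cI^1)\,\big(\phi^0_{H_n}\otimes\phi^1_{H_n}\big)(\cM_k(R_n)).
\end{align*}
By \eqref{eq:t}, $e^{T_n}=P(\cI^0\times\cI^1)/P(\cI^1\times\cI^0)$. The result follows as soon as $\zeta\ge\log(Cqn^2)$. \qed

\subsection{Proof of Lemma~\ref{lem:sub}}
The holes of two consecutive annuli $A_\rho(x_i)$ overlap, and neither hole is contained in the outer box of the other annulus. So closed curves winding around these two holes must intersect. Any two points of a $k_i$-circuit are joined along it by at most $k_i$ pieces. Concatenate such portions. The resulting curve is homotopic in $A$ to the polygon through the $x_i$, because the boxes $\gL_{2\rho}(x_i)$ are convex. Thus
\[
\bigcap_i\cM_{k_i}(A_\rho(x_i))\subset\cM_{\sum_ik_i}(A).
\]
The measure $\phi^0_H\otimes\phi^1_H$ is positively associated when the order on the second factor is reversed. This and monotonicity in the domain give the lemma. \qed

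\subsection{Proof of Lemma~\ref{lem:local}}
We treat $b=0$ and write $A=A_\rho$. Let $\mathcal N$ be the number of open clusters of $\go|_A$ that join the two boundaries of $A$.

\subsubsection{Step 1: there are few crossing clusters}
For $U\subset A$, let $\pi(U)$ be the probability of an open crossing under $\phi^1_A$ in the environment $p^{A\setminus U\to0}$. It is increasing in $U$ and in $p$, and it depends only on $p|_U$. Let $W$ be the maximal number of disjoint sets $U$ with $\pi(U)>1-\gep$. The van den Berg--Kesten argument \cite{BK} gives
\[
\bbP(W\ge k)\le\bbP\big(\pi(A)>1-\gep\big)^k\le(1-\gep)^k.
\]
Indeed, replace the variables $p_e$, one at a time, by $k$ independent copies, the $i$-th copy being used by the $i$-th set. Given all other variables, the event is a union over $i$ of conditions stating that the $i$-th copy lies in an upper interval. Independence can only increase its probability. In particular $\bbE W\le1/\gep$.

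Now sample $\go$ from $\phi^0_\gL$, and mark each crossing cluster independently with probability $a:=\gep/(2q)$. The marked clusters cut $A$ into as many vertex-disjoint sectors. Call a sector {\sl empty} if it contains no crossing cluster. The expected number of sectors is $a\phi^0_\gL[\mathcal N]$. The expected number of empty ones is at most $a^2\phi^0_\gL[\mathcal N]+1$.

Condition on the marked clusters. Let $U$ be the set of edges of one sector that do not touch them, and condition also on all edges outside $U$. The law on $U$ is then a random-cluster measure in which only boundary vertices of $A$ are wired, reweighted by a factor $1-a$ for each crossing cluster. The reweighting favors emptiness, and wiring the two boundaries to each other costs at most a factor $q$. So the sector is empty with probability at least $(1-\pi(U))/q$. This is at least $2a$ for all but $W$ of the sectors. Hence $a^2\phi^0_\gL[\mathcal N]+1\ge2a(a\phi^0_\gL[\mathcal N]-W)$, that is,
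\begin{equation}\label{eq:arms}
\phi^0_\gL[\mathcal N]\le a^{-2}(1+W).
\end{equation}

\subsubsection{Step 2: from one replica to two}
The interfaces of $\go$ that cross $A$ cut it into at most $2\mathcal N$ sectors. In each sector the two sides are joined by a monochromatic path, since otherwise there would be another crossing interface. If no interface crosses $A$, there is a monochromatic circuit. So the pair $(\go,\go)$ has a $(2\mathcal N+1)$-circuit, whose pieces can be taken self-avoiding and along tile sides. By \eqref{eq:arms} and Markov's inequality, with $\phi^0_\gL$-probability at least $1/2$ it has at most $k:=\lceil4a^{-2}(1+W)\rceil+1$ pieces.

Record the endpoints, color and homotopy class of each piece. There are at most $(C\rho^4)^k$ possible lists. For a given list, let $\mathcal E$ be the event that black paths with the prescribed data exist, and let $\mathcal E'$ be the same event for white paths. Then $\mathcal E\times\mathcal E'\subset\cM_k(A)$. For some list, $\phi^0_\gL(\mathcal E\cap\mathcal E')\ge\frac12(C\rho^4)^{-k}$. By \eqref{eq:t},
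\[
\phi^0_\gL(\mathcal E)\,\phi^1_\gL(\mathcal E')\ge\tfrac14(C\rho^4)^{-2k}e^{-t^0(\gL_{2\rho},\gL)}.
\]
The lemma follows with $Y=Ck$. \qed

\section{Propagation of screening when the surface tension is large}\label{sec:prop}

\begin{proposition}\label{prop:prop}
Let $\theta\in(0,1)$ and $\gep_0>0$, and suppose that $\bbE T_n\ge n^\theta$ for all large $n$. There are $\gep>0$ and $C$ with the following property. If $r$ is a sufficiently large $\gep_0$-screening scale, then every dyadic scale in $[Cr,r^{1+\theta/8}]$ is $\gep$-screening with one of the two colors.
\end{proposition}

\noindent{\it Proof.}
By duality we may assume that $r$ is screening with color $0$. Take $N=r^2$ in the definition of the cost. Let $\ell=Kr$ with $K$ dyadic and $32\le K\le r^{\theta/8}$. By Lemma~\ref{lem:rsw}, it is enough to find $j$ and $\delta>0$, independent of $r$ and $K$, for which
\begin{equation}\label{eq:contra}
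\varpi_{2j}(4\ell)\le\delta
\end{equation}
is impossible when $r$ is large. We will bound the surface tension at scale $n=j\ell$ from above by a cut and, assuming \eqref{eq:contra}, from below by a change of the disorder.

\subsection*{Step 1: the upper bound}
For $y\in2\ell\bbZ^2$ set $\kappa_y:=\kappa(A_\ell(y),\gL_{8\ell}(y))$. Let $\gep_1:=16^{-289}$, and choose a quantile $\lambda$ such that
\[
\bbP(\kappa_y>\lambda)\le\gep_1\le\bbP(\kappa_y\ge\lambda).
\]
Call $y$ bad if $\kappa_y>\lambda$. Sites at mutual distance at least $9$ grid steps are independent.

Let $j\ge32$ and $w\le j/8$ be integers, let $n=j\ell$, and consider the sites with $2n\le\|y\|\le2n+2w\ell$. Let $\cG$ be the event that this band contains a nearest neighbor circuit with no bad site. It depends only on the environment outside $\gL_n$. If it fails, the band contains a self-avoiding $*$-connected path of $w$ bad sites, of which at least $w/289$ are independent. By Proposition~\ref{prop:cut} and Lemma~\ref{lem:sub},
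\begin{equation}\label{eq:peierls}
\bbP(\cG^c)\le Cj2^{-w}\qquad\text{and}\qquad T_n\le Cjw\lambda\quad\text{on }\cG.
\end{equation}
We first use this with $w=\lceil10\log r\rceil$ and $j=8w$. As $T_n\le Cn$, we obtain $r^\theta\le\bbE T_n\le C\lambda(\log r)^2+1$, so that
\begin{equation}\label{eq:lambda}
\lambda\ge r^{\theta/2}.
\end{equation}
From now on $j$ is a large constant, $w=\lfloor\sqrt j\rfloor$ and $n=j\ell$.

\subsection*{Step 2: a costly box contains many influential cores}
A {\sl ring} of $y$ is a set $\{x\in2r\bbZ^2:\|x-y\|=R\}$ with $R\in2r\bbZ$ and $\ell+4r<R<2\ell-4r$. There are at least $K/4$ rings, each with at most $8K$ points. For $x$ in a ring of $y$, put $\hat t_x:=t^0(\gL_{2r}(x),\gL_{8\ell}(y))$. By Lemmas~\ref{lem:sub} and \ref{lem:local}, every ring satisfies
\[
\kappa_y\le\sum_{x\in\text{ring}}(\hat t_x+\zeta Y_x).
\]
The sum of $\zeta Y_x$ over all rings has mean at most $CK^2\log r$, which is $o(\lambda)$ by \eqref{eq:lambda}. So with probability at least $\gep_1/2$, every ring has $\sum\hat t_x\ge\lambda/2$.

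Split $2r\bbZ^2$ into its $16$ cosets modulo $8r\bbZ^2$. By pigeonholing, there is a coset $\mathcal X$, the same for all $y$, such that the event
\[
\mathcal L_y:=\Big\{\text{at least $K/64$ rings of $y$ have }\sum_{x\in\text{ring}\cap\mathcal X}\hat t_x\ge\lambda/32\Big\}
\]
has probability at least $\gep_1/32$. Let $\mathcal X_y$ be the set of points of $\mathcal X$ in the rings of $y$, so that $|\mathcal X_y|\le K^2$. Let $\mathcal Y:=16\ell\bbZ^2\cap[-n/2,n/2]^2$, so that $cj^2\le|\mathcal Y|\le j^2$. The blocks at scale $r$ of the points of $\bigcup_{y\in\mathcal Y}\mathcal X_y$ are disjoint and contained in $\gL_n$.

\subsection*{Step 3: a mesoscopic tilt}
For $0\le s\le s_*:=a/K$, define $\tilde\bbP_s$ by
\[
\frac{\mathrm d\tilde\bbP_s}{\mathrm d\bbP}=\prod_{y\in\mathcal Y}\prod_{x\in\mathcal X_y}\Big(1-s+s\frac{\ind_{\cB_x}}{\bbP(\cB_x)}\Big).
\]
The factors are independent, with mean $1$ and variance at most $s^2/\gep_0$. Only those of $\mathcal X_y$ affect $\mathcal L_y$. By the Cauchy--Schwarz inequality, we can fix $a\le\gep_0$, depending only on $\gep_0$, so that
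\begin{equation}\label{eq:L2}
\tilde\bbP_s(\mathcal L_y)\ge\gep_1/64\qquad\text{and}\qquad\tilde\bbP_s(\mathcal A)^2\le2^{j^2}\bbP(\mathcal A)\quad\text{for every event }\mathcal A.
\end{equation}
Let $\tilde\bbE_s^x$ denote the expectation with the factor of $x$ omitted. For bounded $f$,
\begin{equation}\label{eq:russo}
\partial_s\tilde\bbE_sf=\sum_x\big(\tilde\bbE^x_s[f\mid\cB_x]-\tilde\bbE_s^xf\big),\qquad\text{and}\qquad\tilde\bbE_s^xf\ge\tfrac12\tilde\bbE_sf\ \text{ if }f\ge0.
\end{equation}
Write $G:=G_{\gL_{4n}}$ and $t_x:=t^0(\gL_{2r}(x),\gL_{4n})$. We apply \eqref{eq:russo} to $f=G\ind_{\cG}$ and use \eqref{eq:block}. The tilt acts only inside $\gL_n$, so it changes the mean of $f$ by at most $\bbE[T_n\ind_\cG]$. With \eqref{eq:peierls}, this gives
\begin{equation}\label{eq:response}
Cj^{3/2}\lambda\ \ge\ \sum_{y\in\mathcal Y}\int_0^{s_*}\Big(\frac12\tilde\bbE_s\Big[\ind_\cG\sum_{x\in\mathcal X_y}t_x\Big]-K^2\log\frac1{\gep_0}\Big)\,\mathrm ds.
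\end{equation}

\subsection*{Step 4: from $\hat t_x$ to $t_x$}
We now assume \eqref{eq:contra}. Fix $y\in\mathcal Y$, and let $\mathcal D^b$ be the event that $A_{4\ell}(y)$ has no circuit of color $b$. Consider the events
\[
\cU:=\{\phi^1_{\gL_{4n}}(\mathcal D^1)\ge\gep_0/2\},\qquad\mathcal V:=\{\phi^0_{\gL_{4n}}(\mathcal D^0)\ge1/2\}.
\]
Since $\gL_{4n}\subset\gL_{8n}(y)$, each has $\bbP$-probability at most $2\delta/\gep_0$. By \eqref{eq:L2}, each has $\tilde\bbP_s$-probability at most $\delta':=(2^{j^2+1}\delta/\gep_0)^{1/2}$.

For $x\in\mathcal X_y$, let $\phi^{1,x}$ be $\phi^1_{\gL_{4n}}$ with the core of $x$ closed. Call $x$ {\sl fragile} if $\phi^{1,x}(\mathcal D^1)\ge1/2$. If $x$ is not fragile and $\mathcal V$ fails, then \eqref{eq:outer} gives
\begin{align*}
\phi^0_{\gL_{4n}}(\text{core closed})&\ge\tfrac12\,\phi^0_{\gL_{8\ell}(y)}(\text{core closed}),\\
\tfrac12\,\phi^1_{\gL_{4n}}(\text{core closed})&\le\phi^1_{\gL_{8\ell}(y)}(\text{core closed}).
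\end{align*}
In that case, by \eqref{eq:t},
\begin{equation}\label{eq:tt}
t_x\ge\hat t_x-\log4.
\end{equation}

It remains to bound the number $\mathsf N$ of fragile points of $\mathcal X_y$. Suppose that $x$ is fragile and $\cB_x$ holds. Conditioning on the innermost white circuit in $A_{2r}(x)$ gives $\phi^1_{\gL_{4n}}(\mathcal D^1)\ge\gep_0\,\phi^{1,x}(\mathcal D^1)$, so $\cU$ holds. The events $\cB_x$, $\cU$ and $\{x\text{ fragile}\}$ are decreasing in $p$. By the FKG inequality in the block of $x$,
\[
\tilde\bbP^x_s(\cU\mid\cB_x)=\tilde\bbP_s^x(\cU\cup\{x\text{ fragile}\}\mid\cB_x)\ge\tilde\bbP^x_s(\cU)+\tilde\bbP_s^x(x\text{ fragile},\ \cU^c).
\]
The other terms in \eqref{eq:russo} for $f=\ind_\cU$ are non-negative. Hence $\partial_s\tilde\bbP_s(\cU)\ge\frac12\tilde\bbE_s[\mathsf N\ind_{\cU^c}]$, and by Markov's inequality
\begin{equation}\label{eq:fragile}
\frac1{s_*}\int_0^{s_*}\tilde\bbP_s\big(\mathsf N>K/128,\ \cU^c\big)\,\mathrm ds\le\frac{256\,\delta'}{a}.
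\end{equation}

\subsection*{Step 5: conclusion}
Consider the event $\mathcal L_y\cap\cG\cap\mathcal V^c\cap\{\mathsf N\le K/128\}$. By \eqref{eq:peierls}, \eqref{eq:L2} and \eqref{eq:fragile}, its $\tilde\bbP_s$-probability, averaged over $s\in[0,s_*]$, is at least
\[
\frac{\gep_1}{64}-Cj2^{-w}-2\delta'-\frac{256\,\delta'}a.
\]
This exceeds $\gep_1/128$ if $j$ is large and $\delta$ is small in terms of $j$ and $\gep_0$.

On this event, at least $K/128$ of the rings in $\mathcal L_y$ contain no fragile point. By \eqref{eq:tt} and \eqref{eq:lambda},
\[
\sum_{x\in\mathcal X_y}t_x\ge\frac K{128}\Big(\frac\lambda{32}-8K\log4\Big)\ge2^{-13}K\lambda.
\]
Since $K=o(\lambda)$, inequality \eqref{eq:response} becomes $Cj^{3/2}\lambda\ge c\,a\,j^2\lambda$ for large $r$, with absolute constants $c$ and $C$. This is false if $j$ was chosen large enough in terms of $a$. \qed

\section{A variance argument: screening lowers the surface tension}\label{sec:var}

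\begin{proposition}\label{prop:var}
Given $\gep,\eta\in(0,1/2]$, there are $k$ and $C_1$ with the following property. If $n>2^k$ is dyadic and every dyadic scale in $[2^{-k}n,n/4]$ is $\gep$-screening with some color, then
\[
\bbE T_{16n}\le\eta\,\bbE T_n+C_1\log n.
\]
\end{proposition}

The idea is that a screening box cannot shift $G$ by more than the effect of closing its core. If the bound fails, the effects of its sub-boxes add up to more than that. So $G$ is far from additive at every scale, and each scale then uses a fixed part of its variance.

\smallskip
\noindent{\it Proof.}
Take $N=16n$ in the definition of the cost. Set $\sigma:=\bbE T_n$ and $G:=G_{\gL_{4n}}$, and suppose that the conclusion fails. For an edge set $B$ write $\psi_B:=\bbE[G\mid p|_B]-\bbE G$. Let $B_0$ be the set of edges in $[-n,n)^2$. The oscillation of $\psi_{B_0}$ is at most $\sigma$, so $\bbE\psi_{B_0}^2\le\sigma^2$. For dyadic $\rho\le n/4$ we partition $B_0$ into $(n/4\rho)^2$ blocks of side $8\rho$. These partitions are nested.

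\subsection*{Step 1: the effect of one block}
Let $\rho\in[2^{-k}n,n/4]$ be screening with color $b$. For a block $B$ with center $x$ set $u_B:=\bbE\, t^b(\gL_{2\rho}(x),\gL_{4n})$. Apply Proposition~\ref{prop:cut} and Lemmas~\ref{lem:sub} and \ref{lem:local} to the $128n/\rho$ points of $2\rho\bbZ^2$ with norm $32n$, each with its own box of radius $8n$. This gives
\[
\bbE T_{16n}\le\frac{128n}\rho\Big(\bbE\,t^b(\gL_{2\rho},\gL_{8n})+C\log n\Big).
\]
As $\gL_{4n}\subset\gL_{8n}(x)$, the expectation on the right is at most $u_B$. Hence, if $C_1$ is large in terms of $k$, $\gep$ and $q$,
\begin{equation}\label{eq:ulow}
u_B\ge\frac{\eta}{128}\frac{\sigma\rho}n+2\log\frac1\gep\qquad\text{for every block }B.
\end{equation}
Suppose that $b=0$. By \eqref{eq:block} and \eqref{eq:ulow},
\begin{equation}\label{eq:shift}
\bbE[\psi_B\mid\cB_x]\le-u_B/2,
\end{equation}
so $\bbE\psi_B^2\ge\gep u_B^2/4$. Orthogonality gives $\sum_B\bbE\psi_B^2\le\sigma^2$. In particular $\sigma>0$, and
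\begin{equation}\label{eq:uup}
u_B\le\frac{12}{\sqrt\gep}\frac{\sigma\rho}n\qquad\text{for at least half of the blocks.}
\end{equation}
For $b=1$ the same holds with $-\psi_B$ in place of $\psi_B$.

\subsection*{Step 2: failure of additivity}
Fix a dyadic $m_0\ge1024\,\eta^{-1}(1+12/\sqrt\gep)$. Suppose that $\rho'$ and $\rho=m\rho'$ are screening with the same color, say $0$, where $m\in\{m_0,m_0^2\}$. Let $B$ be a block at scale $\rho$, with center $x$, that satisfies \eqref{eq:uup}. Let $Q$ be the set of edges in $x+[-2\rho,2\rho)^2$. It lies in the core of $x$, so $\psi_Q\ge-u_B$ everywhere. It is also the union of $m^2/4$ blocks $B'$ at scale $\rho'$. Put
\[
\Xi_B:=\psi_Q-\sum_{B'\subset Q}\psi_{B'}.
\]
Let $\mathcal A$ be the intersection of the independent events $\cB_{x'}$ attached to these smaller blocks. Then $\bbP(\mathcal A)\ge\gep^{m_0^4}$. By \eqref{eq:ulow} and \eqref{eq:shift} at scale $\rho'$,
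\[
\bbE[\Xi_B\mid\mathcal A]\ge\Big(\frac{m\eta}{1024}-\frac{12}{\sqrt\gep}\Big)\frac{\sigma\rho}n\ge\frac{\sigma\rho}n.
\]
Summing over the blocks that satisfy \eqref{eq:uup}, we find
\begin{equation}\label{eq:share}
\sum_B\bbE\,\Xi_B^2\ge\gep^{m_0^4}\sigma^2/32.
\end{equation}

\subsection*{Step 3: summing over scales}
Write the orthogonal (Hoeffding) decomposition $\psi_{B_0}=\sum_{\emptyset\ne S\subset B_0}g_S$, for which $\psi_B=\sum_{\emptyset\neq S\subset B}g_S$. The left side of \eqref{eq:share} is a sum of terms $\bbE g_S^2$ over distinct sets $S$. Each of these sets lies in a block at scale $\rho$, but in no block at scale $\rho'$. Pairs of scales with disjoint intervals $(\rho',\rho]$ therefore use disjoint families of sets. Since $\sum_S\bbE g_S^2\le\sigma^2$, there can be at most $32\,\gep^{-m_0^4}$ such pairs.

On the other hand, two of any three scales $\rho'$, $m_0\rho'$, $m_0^2\rho'$ in our range share a color. For $k$ large in terms of $\gep$ and $\eta$, this is a contradiction. \qed

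\section{Proofs of Theorems~\ref{th:mix} and \ref{th:rsw}}\label{sec:end}

\subsection{Proof of Theorem~\ref{th:mix}}
Suppose that the $\limsup$ lies in $(0,1)$. Then the hypotheses of Lemma~\ref{lem:start} hold for some $\theta$, so there are arbitrarily large $\gep_0$-screening scales $r$. Moreover, \eqref{eq:ccfs} gives
\begin{equation}\label{eq:big}
\bbE T_n\ge n^\theta\qquad\text{for all large }n.
\end{equation}
By Proposition~\ref{prop:prop}, all dyadic scales in $[Cr,r^{1+\theta/8}]$ are $\gep$-screening, with $\gep$ and $C$ independent of $r$.

Let $k$ be given by Proposition~\ref{prop:var} for $\eta=16^{-20/\theta}$. Let $n_0$ be the smallest dyadic number above $2^kCr$, and set $n_i:=16^in_0$ and $i_*:=\lfloor\frac\theta{10}\log_{16}r\rfloor$. For large $r$ we have $n_{i_*}\le r^{1+\theta/8}$, so the proposition applies at each $n_i$ with $i<i_*$. Starting from $\bbE T_{n_0}\le Cr$, we obtain
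\[
\bbE T_{n_{i_*}}\le Cr\,\eta^{i_*}+C\log r\le C'\log r.
\]
This contradicts \eqref{eq:big}. Theorem~\ref{th:mix} follows, and with it Theorem~\ref{th:main}. \qed

\subsection{Proof of Theorem~\ref{th:rsw}}
By Lemma~\ref{lem:rsw}, all large dyadic scales are $\gep$-screening for a fixed $\gep$. Proposition~\ref{prop:var} with $\eta=1/2$ gives $\bbE T_n\le C\log n$ for large dyadic $n$. The bound on $\gD_n$ follows from \eqref{eq:ccfs} and monotonicity.

Let $n$ be dyadic, let $\Phi:=\phi^1_{\gL_n}(\go_{e_0})$, and let $h(s)=\bbE_s\Phi$ as in Section~\ref{sec:tilt}. For dyadic $m<n$ we have
\[
0\le\Phi-\phi^0_{\gL_m}(\go_{e_0})\le\phi^1_{\gL_m}(\go_{e_0})-\phi^0_{\gL_m}(\go_{e_0}),
\]
and the two measures on $\gL_m$ do not depend on the couplings outside $\gL_m$. By \eqref{eq:contig}, for $|s|\le s_n$,
\[
\mathrm{Cov}_s\Big(\Phi,\sum_{e\in\gL_{2m}\setminus\gL_m}J_e\Big)\le Cm\,(2\gD_m+n^{-2})\le C\log n.
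\]
Summing over $m$ gives $h'(s)\le C(\log n)^2$ on $[-s_n,s_n]$. Then \eqref{eq:sand} yields
\[
\tilde\sD(s_n)\le Cs_n(\log n)^2+C\frac{\log n}n\le C's_n(\log n)^2.
\]
The claim follows from \eqref{eq:equiv} and the monotonicity of $\tilde\sD$. \qed

\end{document}
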